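\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\MKtP}{\mathrm{MKtP}}
\newcommand{\Poly}{\mathrm{P}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\eps}{\varepsilon}

\title{Lower bounds for Levin's Kt complexity:\\ the case of plain programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is a long-standing question whether Levin's time-bounded Kolmogorov complexity $\Kt$ can be computed in polynomial time. We study this question for plain programs (which need not be self-delimiting) that print their whole output. We answer it in the negative for the usual universal machines, and we determine how far relativizing proofs can go for other machines.

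We show that if the universal machine simulates two-tape machines with overhead $O((\log t)^{1-\eps})$, then for some $\delta>0$ no deterministic algorithm running in time $2^{n^\delta}$ computes $\Kt$, or even approximates it within a small multiple of $\log \Kt$. The proof relativizes. In contrast, there are a universal machine with overhead $O(\log t)$ and an oracle relative to which $\Kt$ can be computed exactly in polynomial time.
\end{abstract}

\section{Introduction}

Levin \cite{Lev84} proposed to charge a description of a string both for its length and for the logarithm of its running time. The least such charge is the complexity $\Kt(x)$. The problem $\MKtP$ of deciding whether $\Kt(x)\le k$ is solvable in exponential time, and Allender, Buchman, Kouck\'y, van Melkebeek and Ronneburger \cite{ABK06} showed that it is complete for $\EXP$ under $\Poly/\mathrm{poly}$ reductions. Later, Liu and Pass \cite{LP21} showed that its average-case hardness characterizes the existence of one-way functions.

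Since $\Poly\ne\EXP$, one might suppose that such a problem is already known to lie outside $\Poly$. But the reductions are nonuniform, and so the time hierarchy theorem does not apply. The following question goes back to \cite{ABK06}, and is still listed as open in the recent survey \cite{GNO26}.

\medskip
\textbf{Research question:} \emph{Can $\MKtP$ be solved in deterministic polynomial time?}
\medskip

There has been progress on related questions. Oliveira \cite{Oli19} proved a quasi-polynomial lower bound for a randomized analogue of $\Kt$. Hirahara \cite{Hir20} proved that $\MKtP$ is not in $\Poly$-uniform $\mathrm{ACC}^0$, and that Kolmogorov complexity with a fixed superpolynomial time bound cannot be computed in polynomial time. For $\Kt$ itself and unrestricted algorithms, the best lower bounds are due to Brandt \cite{Bra24}, who ruled out linear time, and quadratic time in models that have a linear-time universal simulation. On the side of barriers, Ren and Santhanam \cite{RS22} gave an oracle relative to which $\Kt$ can be approximated within a factor of $2+\eps$ in polynomial time. As Brandt points out, no barrier was known for the exact problem.

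The definition of $\Kt$ varies among these papers, and at the precision we need the differences matter. Levin's programs are self-delimiting, and those of \cite{ABK06} produce one requested bit at a time. We treat the version in which a program is an arbitrary string and must print all of $x$. We prove that for the usual universal machines there is a $\delta>0$ such that
\[
\MKtP\notin\DTIME(2^{n^\delta}).
\]
Some assumption about the universal machine turns out to be unavoidable, as long as the proof relativizes. Our results are arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:players} we construct a list of far fewer than $2^g$ strings, one of which has $\Kt$ complexity greater than $g$. The list is produced by many players who work independently, each examining only a small fraction of the programs.
\item In Section~\ref{sec:lower} we derive the lower bound. It holds for every universal machine with overhead $(\log t)^{1-\eps}$ on two-tape machines, and under two other common ways of counting time. It also holds for approximation within a small multiple of $\log\Kt$.
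\item In Section~\ref{sec:oracle} we show that relativizing arguments can reach neither overhead $\log t$ nor a large multiple of $\log n$ as the error. This gives an oracle for the exact problem, for a suitable universal machine. For all efficient universal machines, it improves the factor $2+\eps$ of \cite{RS22} to an additive $O(\log n)$.
\end{itemize}
We end with some open problems.

We regard the lower bound as the main result, and Section~\ref{sec:players} contains its main new idea. The oracle constructions are more elementary; their purpose is to explain the hypotheses of the lower bound.

\section{Preliminaries}

For background we refer to \cite{AB09,LV}. Logarithms are to base $2$. Machines are deterministic multitape Turing machines with a read-only input tape, whose ends are marked, and a write-only output tape, which receives at most one bit per step. A \emph{two-tape machine} has two work tapes, over any finite alphabet.

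\begin{definition}
For a machine $U$, let
\[
\Kt(x)=\min\{|p|+\lceil\log t\rceil : U(p)\text{ prints $x$ and halts within $t$ steps}\},
\]
and let $\MKtP=\{(x,k):\Kt(x)\le k\}$, where $k$ is written in binary.
\end{definition}

Thus $\Kt(x)\le g$ if and only if $U(p)$ halts with output $x$ within $2^{g-|p|}$ steps for some $p$ with $|p|\le g$.

\begin{definition}\label{def:overhead}
$U$ has \emph{overhead $\phi$} on a class of machines if for each $M$ in the class there is a constant $c$ with the following property. Whenever $M(y)$ halts with output $x$ within $t\ge|y|+2$ steps, there is a $p$ with $|p|\le|y|+c$ such that $U(p)$ halts with output $x$ within $c\,t\,\phi(t)$ steps. For $0<\eps\le1$, we call $U$ \emph{$\eps$-efficient} if it has overhead $(\log t)^{1-\eps}$ on two-tape machines.
\end{definition}

We will need two classical results.

\begin{theorem}[\cite{HS66}]\label{thm:hs}
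A computation of $t$ steps on a fixed number of tapes, starting from data of size at most $t$, can be carried out on two tapes in $O(t\log t)$ steps.
\end{theorem}

The usual way to build a universal machine is to keep the transition table of a two-tape machine on a spare tape, and to consult it at each step. The resulting $U$ is $1$-efficient. By Theorem~\ref{thm:hs}, it also has overhead $\log t$ on all multitape machines.

\begin{theorem}[\cite{Sud97,GS99}]\label{thm:gs}
Given a set $Z\subseteq\F_q^2$ and positive integers $d$ and $a$ with $a^2>d|Z|$, one can list all polynomials of degree less than $d$ whose graphs contain at least $a$ points of $Z$, deterministically and in time polynomial in $q$.
\end{theorem}

\section{How to make short programs cooperate}\label{sec:players}

An algorithm for $\Kt$ might seem to defeat itself at once. A short, fast program cannot be allowed to discover a complex string, since it could then print that string. Buhrman and Mayordomo \cite{BM97}, and Allender, Buhrman, Friedman and Loff \cite{ABFL14}, used this observation to show that long queries made by simple reductions are nonrandom. It is also behind the bounds of \cite{Bra24}, and it will be the last step of our proof.

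Applied directly, however, it falls just short. Suppose that the algorithm takes time $T$, and we try strings until we find one with $\Kt(x)>g$. This can take about $2^g$ tries, and we learn only that $\Kt(x)\le g+\log T+O(\log g)$. The programs that may run for much longer than $T$ are too few to be responsible for all these tries. We could try to avoid the outputs of the other programs by running them ourselves. But that takes about $2^g\log T$ steps, which is again too much.

There is one resource that we have not used. For \emph{each} length $\ell$, the programs of length $\ell$ have $2^g$ steps among them, and there are many lengths. (This is the feature of plain programs that causes Martin-L\"of's complexity oscillations \cite{ML71}.) So there is enough time in total, if it can be pooled among programs that have no apparent way to communicate.

In fact they do have a way. Every string that one of them submits to the algorithm must be the output of some program, and whoever runs that program will see the string. We will arrange that each participant announces a label that comes ``after'' all the labels it has seen. A counting argument will then show that the labels travel around a short cycle, which is impossible.

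\subsection{Labels that forbid short cycles}

Let $2\le H\le B$ be integers. A \emph{label} is a tuple $y=(S_0(y),\dots,S_{H-1}(y))$ of subsets of $\{1,\dots,B^{H+1}\}$ with $|S_e(y)|\le B^e$ for each $e$. For a set $Y$ of at most $B$ labels, let $\nxt(Y)$ be the label with
\[
S_0=\{s\},\qquad S_e=\bigcup_{y\in Y}S_{e-1}(y)\quad(1\le e<H),
\]
where $s$ is the least positive integer that occurs in no component of any $y\in Y$. Fewer than $2B^H$ integers occur, so this is indeed a label.

These labels extend the ``sting and antistings'' labels of Alon et al.\ \cite{AAD15} to depth $H$. Digraphs of large girth in which all small sets are dominated were obtained in a different way in \cite{AHL15}.

\begin{proposition}\label{prop:labels}
Let $1\le h\le H$. There are no sets $Y_0,\dots,Y_{h-1}$, each of at most $B$ labels, such that $\nxt(Y_e)\in Y_{(e+1)\bmod h}$ for all $e<h$.
\end{proposition}

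\begin{proof}
Let $s$ be the element of $S_0(\nxt(Y_0))$. By induction, $s\in S_e(\nxt(Y_e))$ for each $e<h$. But $\nxt(Y_{h-1})\in Y_0$, and $s$ occurs in no label of $Y_0$.
\end{proof}

\subsection{Description of the players}

Fix a machine $U$ and an integer $\kappa\ge7$. All remaining parameters are functions of a power of two $z$, which we always take to be sufficiently large:
\[
\begin{array}{llll}
g=z^\kappa, & n=g^5, & \lambda=z^{\kappa-2}, & m=2^\lambda,\\[2pt]
r=32z, & w=z+20, & D=2^{g-\lambda-z}, & H=2\kappa,\\[2pt]
B=m^4, & d=B^{H+2}, & q=B^{H+4}. &
\end{array}
\]
Constants in $O$-notation may depend on $\kappa$ and on the machines involved, but not on $z$. Note that $\log q=O(\lambda)=o(g)$ and that $r\lambda\le g/4$. A label can be written with $HB^{H+1}\le d$ bits. Taking these bits as coefficients, we associate to each label $y$ a distinct polynomial $P_y$ over $\F_q$ of degree less than $d$.

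In this section a \emph{program} is a string $p$ with $|p|\le g$, and its \emph{allowance} is $2^{g-|p|}$ steps. It is \emph{slow} if $|p|<g-w$, and \emph{fast} otherwise. There are fewer than $2^{g-w}$ slow programs.

There are $m$ \emph{players}, named by the strings of length $\lambda$. The \emph{address} of a fast program is its last $r\lambda$ bits, read as an $r$-tuple of players. Addresses are uniformly distributed among the fast programs of each length. Hence
\begin{equation}\label{eq:density}
\text{a set of addresses of density $\rho$ accounts for at most $\rho\,2^{g+1}$ fast programs.}
\end{equation}
The \emph{view} of player $j$ consists of the fast programs whose address has $j$ as an entry.

A \emph{card} is a quadruple $(i,a,b,c)$, where $i$ is a player, $a,b\in\F_q$, and $0\le c<D/q$. We write the four fields with fixed widths and pad with zeros to obtain a string of length $n$. The pair $(a,b)$ is the \emph{point} of the card. Player $j$ does the following.
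\begin{enumerate}
\item Run $U$ on each program in the view of $j$, for its allowance. Whenever it halts with a card as output, record the point of that card.
\item Call a point \emph{popular} if it was recorded at least $D/(8mq)$ times. Let $Y_j$ be the set of labels $y$ such that the graph of $P_y$ contains at least $q/(8m)$ popular points.
\item Let $y_j=\nxt(Y_j)$. The \emph{hand} of $j$ consists of the $D$ cards $(j,a,P_{y_j}(a),c)$, for all $a\in\F_q$ and $0\le c<D/q$.
\end{enumerate}
The next proposition shows that the last step is well defined.

\begin{proposition}\label{prop:list}
We have $|Y_j|<B$. Given the popular points, $Y_j$ can be computed in time polynomial in $q$.
\end{proposition}

\begin{proof}
There are fewer than $2^{g+1}$ records. So the set $Z$ of popular points satisfies
\[
|Z|\le 2^{g+1}\cdot\frac{8mq}{D}=16m^22^zq\le\frac{m^3q}{16}.
\]
The graphs of two distinct polynomials of degree less than $d$ share fewer than $d$ points. If $Y_j$ had $B$ members, their graphs would cover at least
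\[
B\cdot\frac{q}{8m}-\frac{B^2d}{2}=\frac{m^3q}{8}-\frac q2>\frac{m^3q}{16}
\]
points of $Z$, which is impossible. Also $d|Z|\le q^2/(16m^5)<(q/(8m))^2$. Thus we can apply Theorem~\ref{thm:gs}, and discard the polynomials that do not encode labels.
\end{proof}

\subsection{Some player holds a complex string}

The hands contain only $mD=2^{g-z}$ cards in all, so counting alone does not provide a card of complexity greater than $g$. Nonetheless there is one. (In the language of \cite{VW23,CHR25}, the players together output a short list of candidates for an instance of the Missing String problem.)

\begin{theorem}\label{thm:hand}
For all large $z$, some player's hand contains a card $x$ with $\Kt(x)>g$.
\end{theorem}

\begin{proof}
Assume otherwise. For each card in each hand, choose a program that prints it and halts within its allowance. Call this program a \emph{witness} of the player who holds the card. Each player has $D$ witnesses, and different players have disjoint sets of witnesses. Say that $j$ \emph{hears} $i$, and write $i\to j$, if at least $D/(4m)$ witnesses of $i$ lie in the view of $j$.

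\begin{claim}\label{clm:hear}
If $i\to j$, then $y_i\in Y_j$.
\end{claim}

\begin{proof}
For each $a\in\F_q$, exactly $D/q$ witnesses of $i$ print a card with point $(a,P_{y_i}(a))$. Consider those that lie in the view of $j$. The points that are not popular for $j$ account for fewer than $q\cdot D/(8mq)=D/(8m)$ of them. So at least $D/(8m)$ of them belong to popular points, and this requires at least $q/(8m)$ popular points on the graph of $P_{y_i}$.
\end{proof}

By Claim~\ref{clm:hear} and Proposition~\ref{prop:labels}, the relation $\to$ has no closed walk of length between $1$ and $H$. We will find such a walk.

One difficulty is that nobody runs the slow programs. A player whose witnesses are slow is not heard, and other players' witnesses might be seen mainly by such players. We begin by setting aside all the players affected in this way. Given a set $X$ of players, call a program \emph{lost} if it is slow, or if it is fast and at least $r/8$ entries of its address lie in $X$.

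\begin{claim}\label{clm:lost}
There is a set $X$ of fewer than $2^{-16}m$ players such that each player outside $X$ has fewer than $D/4$ lost witnesses.
\end{claim}

\begin{proof}
Start with $X=\emptyset$. As long as some player outside $X$ has at least $D/4$ lost witnesses, add one such player to $X$. A lost program remains lost as $X$ grows. If $|X|$ ever reached $2^{-16}m$, there would be at least $2^{-16}mD/4=2^{g-z-18}$ lost programs.

At that moment, the addresses with at least $r/8$ entries in $X$ would have density at most $2^r(2^{-16})^{r/8}=2^{-r}$. By (\ref{eq:density}), the number of lost programs would be at most
\[
2^{g-w}+2^{g+1-r}\le2\cdot2^{g-z-20}<2^{g-z-18}.
\]
So the process stops earlier.
\end{proof}

Fix this $X$, and let $G$ be the set of the other players. For $K\subseteq G$, let $N(K)$ be the set of players in $G$ who hear some member of $K$. Write $\mu(K)=|K|/m$ and $\alpha(K)=\log(1/\mu(K))$.

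\begin{claim}\label{clm:expand}
Let $K\subseteq G$ be nonempty. Then $N(K)$ is nonempty, and either $\mu(N(K))>1/2$ or $\alpha(N(K))\le\alpha(K)/z$.
\end{claim}

\begin{proof}
Let $i\in K$. Fewer than $D/4$ witnesses of $i$ are lost. At most $m\cdot D/(4m)=D/4$ of them lie in the view of a player who does not hear $i$. Consider any of the remaining witnesses, of which there are at least $D/2$. It is fast, all entries of its address hear $i$, and at least $7r/8$ of these entries lie in $G$. Summing over $i\in K$, we obtain at least $|K|D/2=\mu(K)2^{g-z-1}$ fast programs whose addresses have at least $7r/8$ entries in $N(K)$. In particular, $N(K)\ne\emptyset$.

Let $\nu=\mu(N(K))$, and suppose that $\nu\le1/2$. The density of such addresses is at most
\[
\binom{r}{r/8}\nu^{7r/8}\le32^{r/8}\,\nu^{7r/8}\le\nu^{r/4}=\nu^{8z}.
\]
Here we used $\binom{r}{r/8}\le(8\mathrm{e})^{r/8}$ and $32\le\nu^{-5}$. By (\ref{eq:density}) we get $\mu(K)2^{-z-2}\le\nu^{8z}$. Since $\alpha(N(K))\ge1$, it follows that
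\[
8z\,\alpha(N(K))\le\alpha(K)+z+2\le\alpha(K)+3z\,\alpha(N(K)),
\]
and the claim follows.
\end{proof}

Now take any $i\in G$, and put $K_0=\{i\}$ and $K_{e+1}=N(K_e)$. We have $\alpha(K_0)=z^{\kappa-2}$. If $K_1,\dots,K_\kappa$ all had density at most $1/2$, Claim~\ref{clm:expand} would give $1\le\alpha(K_\kappa)\le z^{-2}$. Hence one of them has density greater than $1/2$.

Write $i\Rightarrow j$ if there is a walk from $i$ to $j$ of length between $1$ and $\kappa$. We have shown that $\Rightarrow$ holds for more than $|G|m/2\ge|G|^2/2$ ordered pairs from $G$. Thus $i\Rightarrow j$ and $j\Rightarrow i$ for some $i$ and $j$, possibly equal. This gives a closed walk of length at most $2\kappa=H$, which is the desired contradiction.
\end{proof}

\section{A Subexponential Lower Bound}\label{sec:lower}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $U$ be $\eps$-efficient, and let $0\le\gamma<\eps$. There is a $\delta>0$ such that no deterministic algorithm $A$, running in time $O(2^{N^\delta})$ on inputs of length $N$, satisfies the following for all $x$ and all $k\ge1$:
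\begin{enumerate}
\item if $\Kt(x)\le k-\gamma\log k$, then $A$ accepts $(x,k)$;
\item if $\Kt(x)>k$, then $A$ rejects $(x,k)$.
\end{enumerate}
In particular, $\MKtP\notin\DTIME(2^{N^\delta})$, and so $\MKtP\notin\Poly$.
\end{theorem}

We keep the parameters of Section~\ref{sec:players}. Before giving the proof, we bound the work done by a single player. Applying Theorem~\ref{thm:hs} to all of it at once would lose a factor of $g$, which we cannot afford. Fortunately, most of the work consists of short runs that can be simulated separately.

\begin{proposition}\label{prop:cost}
Let $A$ run in time $O(2^{N^\delta})$, where $\delta=1/(10\kappa)$. Given $z$ and a player $j$, a two-tape machine can generate the hand of $j$, run $A$ on $(x,g)$ for each card $x$ in it, and report the first rejected card, if any, in $O(z^42^{g-\lambda})$ steps.
\end{proposition}

\begin{proof}
A program whose allowance is less than $n$ cannot print a card. So in Step~1 we need only consider the lengths $\ell$ with $g-w\le\ell\le g-\log n$. For each such $\ell$ and each of the $r$ entries of the address, we enumerate the $2^{\ell-\lambda}$ programs that have $j$ in that entry. We skip those that also have $j$ in an earlier entry. The number of programs enumerated is at most $R=2r2^{g-\lambda}/n$, and the sum of their allowances is at most $rw2^{g-\lambda}$.

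A \emph{trial} consists of running $U$ on one program for its allowance $s$, checking whether the output is a card, and extracting its point. Since $n\le s\le2^w$, a trial takes $O(sw)$ steps on a multitape machine with a binary clock. By Theorem~\ref{thm:hs} it takes $O(sw^2)$ steps on two tapes. So all the trials together take $O(rw^32^{g-\lambda})=O(z^42^{g-\lambda})$ steps.

We keep the records on the first tape, followed by a header of $O(g)$ symbols that holds the parameters, $j$, and the current program. Each trial is run to the right of the header, and on the second tape, and its traces are then erased. Appending a record, shifting the header and advancing to the next program take $O(g^3)$ steps. The total for this bookkeeping is $O(Rg^3)=O(2^{g-\lambda}/g)$.

The remaining work can be done on a multitape machine as follows.
\begin{itemize}
\item Each record has at most $g$ bits. Merge sort and one further pass find the popular points in $O(Rg^2)$ steps.
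\item By Proposition~\ref{prop:list}, we can compute $Y_j$, the label $y_j$, and all values of $P_{y_j}$ in $q^{O(1)}=2^{O(\lambda)}$ steps. This includes constructing $\F_q$ by exhaustive search.
\item Each input $(x,g)$ has length at most $2n$, and $(2n)^\delta\le2\sqrt z$. So writing down the $D$ cards and running $A$ on them takes $D\cdot(n^{O(1)}+O(2^{2\sqrt z}))$ steps.
\end{itemize}
Each of these three bounds is $O(2^{g-\lambda}/g)$. By Theorem~\ref{thm:hs}, this work takes $O(2^{g-\lambda})$ steps on two tapes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $\kappa$ with $\eps-6/\kappa>\gamma$; then $\kappa\ge7$. Let $\delta=1/(10\kappa)$, and suppose that $A$ exists. We define a two-tape machine $M$ that distributes the players among inputs of many different lengths.

On input $y$, the machine $M$ looks for a power of two $z$ such that $\lambda=z^{\kappa-2}$ satisfies
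\[
\lambda/2\le|y|<3\lambda/4.
\]
There is at most one such $z$, and if there is none then $M$ halts. Thus $M$ learns all the parameters without spending any description length on them. Let $u$ be the number $|y|-\lambda/2$, written with exactly $\log(\lambda/4)$ bits. For each player whose name begins with $uy$, the machine $M$ carries out the procedure of Proposition~\ref{prop:cost}. As soon as $A$ rejects a card, $M$ prints that card and halts.

Every player is assigned to some $y$. Indeed, the first $\log(\lambda/4)$ bits of the name specify $u$, and hence $|y|$, and the next $|y|$ bits specify $y$. The name is long enough, since $\log(\lambda/4)+3\lambda/4\le\lambda$. Each $y$ is assigned $4\cdot2^{\lambda-|y|}/\lambda$ players. Therefore $M(y)$ halts within
\[
t=O\bigl(z^42^{g-|y|}/\lambda\bigr)\le2^g
\]
steps.

Let $z$ be large. By Theorem~\ref{thm:hand}, some hand contains a card of complexity greater than $g$, and $A$ rejects that card. So for some $y$, the machine $M(y)$ prints a card $x$ such that $A$ rejects $(x,g)$. By the first property of $A$,
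\[
\Kt(x)>g-\gamma\log g.
\]
On the other hand, $U$ is $\eps$-efficient, and so
\begin{align*}
\Kt(x)&\le|y|+\log t+(1-\eps)\log g+O(1)\\
&\le g+\bigl(4-(\kappa-2)+(1-\eps)\kappa\bigr)\log z+O(1)\\
&=g-(\eps-6/\kappa)\log g+O(1).
\end{align*}
For large $z$ these two bounds are incompatible.
\end{proof}

For the usual universal machine and the exact problem, we may take $\kappa=7$ and $\delta=1/70$. We have not tried to optimize this exponent.

\subsection{Other ways of counting time}

Two other conventions are in common use. One applies the Hennie--Stearns shifting scheme directly to each tape of the simulated machine, as in \cite{AB09}. In that scheme a shift of $2^i$ cells happens at most once per $\Omega(2^i)$ moves of the corresponding head, and only after that head has visited $\Omega(2^i)$ cells. The other convention counts the steps of the described machine, and charges nothing for simulation. The next corollary covers both.

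\begin{corollary}\label{cor:other}
Theorem~\ref{thm:main} holds with $\eps=1$ in each of the following settings.
\begin{enumerate}
\item $U$ simulates every multitape machine with constant additive cost in description length, and in time $O(t+\sum_e t_e\log s_e)$. Here $t$ is the simulated time, and the head of work tape $e$ moves $t_e$ times and visits $s_e$ cells.
\item A program consists of the transition table of a multitape machine with each bit doubled, followed by $01$ and an input $y$. Its time is the number of steps that this machine takes on $y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:hand} makes no assumption about how programs are executed. So it suffices to check that each player is still charged $O(z^42^{g-\lambda})$ steps.

In the first setting, let $M$ be a multitape machine that reserves some tapes for the trials, and returns their heads to the origin after each trial. Only $2^{O(w)}$ cells of these tapes are ever visited. The trials take $O(rw^22^{g-\lambda})$ steps per player, and each move on a reserved tape is charged $O(w)$. All other work takes $O(2^{g-\lambda}/g)$ steps per player, and each of those steps is charged $O(g)$.

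In the second setting, only the cost of the trials changes. The constant in Theorem~\ref{thm:hs} is polynomial in the size of the transition table. So a trial of a program whose table has $v$ bits costs an extra factor of $v^{O(1)}$. Among the strings of a given length, at most a $2^{-v}$ fraction have a table of $v$ bits. For $v\le g/4$ this remains true after we fix an entry of the address, because the address does not overlap the table. These programs thus contribute a factor of $\sum_v2^{-v}v^{O(1)}=O(1)$. The programs with $v>g/4$ make up at most a $2^{1-g/4}$ fraction of each length, and $2^{1-g/4}g^{O(1)}\le1/m$. So they too fit within the bound.
\end{proof}

\section{Logarithmic Overhead and Logarithmic Error}\label{sec:oracle}

It is customary to ask of a universal machine only that it have overhead $\log t$. It would be pleasant to prove Theorem~\ref{thm:main} under that assumption alone, or to tolerate an arbitrary logarithmic error. We now show that either improvement would require a proof that does not relativize.

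An oracle machine has a write-only query tape, which is erased after each query. Thus a query of length $N$ takes at least $N$ steps. In Definition~\ref{def:overhead} we now require the constant $c$ to be independent of the oracle. The proof of Theorem~\ref{thm:main} is unaffected when all machines are given the same oracle, since it only runs $U$ and $A$ as subroutines.

\begin{theorem}\label{thm:oracle}
\mbox{}
\begin{enumerate}
\item For every $U$ with polynomial overhead on multitape oracle machines, there are an oracle $\mathcal O$ and a function $V$, computable in polynomial time relative to $\mathcal O$, such that
\[
V(x)\le\Kt^{\mathcal O}(x)\le V(x)+O(\log|x|).
\]
\item There are a machine $U$ with overhead $\log t$ on multitape oracle machines, and an oracle $\mathcal O$, such that $\MKtP^{\mathcal O}\in\Poly^{\mathcal O}$.
\end{enumerate}
\end{theorem}

Both parts use the same stage construction. The oracle announces the complexity of each string. If the announcement for $x$ is requested before $x$ has been printed, we give $x$ a short description on the spot. In this section $n$ denotes $|x|$, and the parameters of Section~\ref{sec:players} are no longer in force.

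\subsection{Description of the construction}

Choose $n_0$ so large that $\Kt^{\mathcal O}(x)\le2n$ for every oracle whenever $n\ge n_0$. We may increase $n_0$ later. The values of $\Kt^{\mathcal O}$ on shorter strings will be built into the algorithm, so we ignore such strings.

The oracle has two parts. For each $x$ and each $k\le2n$ there is a \emph{table entry}, namely $0\langle x,k\rangle$ padded to length $n^5$. It will belong to $\mathcal O$ if and only if $V(x)\le k$.

The other part consists of \emph{positions} $(p,a)$, where $p$ is a string and $a\ge1$. The position $(p,a)$ owns the strings $1\langle p,a,i\rangle$ for $i\ge0$. We use a standard encoding, whose length is linear in $|p|+\log a+\log(i+2)$ and is at least $|p|$. To \emph{store} $x$ at $(p,a)$, we put $1\langle p,a,0\rangle$ into $\mathcal O$, and let the answers for $i=1,\dots,2n+1$ spell out a self-delimiting code for $x$. From then on, $p$ is \emph{used}. Let $S$ be the machine that, on input $p$, tests $1\langle p,a,0\rangle$ for $a=1,2,\dots$ until the answer is yes, and then reads and prints the stored string.

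At stage $g=0,1,2,\dots$ we continue the run of $U$ on each $p$ with $|p|\le g$, until it has halted or made $2^{g-|p|}$ steps in all. We follow three rules.
\begin{itemize}
\item[(a)] If the run halts with output $x$, and $V(x)$ is undefined, set $V(x)=g$.
\item[(b)] If the run queries a table entry for $x$, and $V(x)$ is undefined, set $V(x)=g$. Also store $x$ at a position $(p',a)$ such that $p'$ is unused and no string owned by $(p',a)$ has been queried.
\item[(c)] If the run queries any other string whose membership is undecided, keep that string out of $\mathcal O$.
\end{itemize}
Strings that are never decided are also kept out of $\mathcal O$.

No answer is ever changed, so these runs agree with the final oracle. By rule (a), we have $V(x)\le\Kt^{\mathcal O}(x)$, with equality if that rule defined $V(x)$. By the choice of $n_0$, the value $V(x)$ is defined by the end of stage $2n$. It can therefore be read from the table in polynomial time. Whenever rule (b) is applied, we have
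\begin{equation}\label{eq:range}
5\log n\le g\le2n,
\end{equation}
where the first inequality holds because the query has length $n^5$. It remains to choose the position in rule (b).

\begin{proof}[Proof of Theorem~\ref{thm:oracle}, part 1]
At most $(g+1)2^g$ steps are simulated up to the end of stage $g$. So at most that many strings $p$ are mentioned in queries to positions, and at most that many are used. Choose a $p$ of length $g+\lceil\log(g+1)\rceil+2$ that is of neither kind, and store $x$ at $(p,1)$. Then $S(p)$ prints $x$ in time polynomial in $n$. Hence $\Kt^{\mathcal O}(x)\le g+O(\log n)$.
\end{proof}

\subsection{Making the table exact}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}, part 2]
Let $U_0$ be a universal oracle machine with overhead $\log t$ that makes exactly the queries of the machine it simulates. Let $c$ be a constant, to be chosen below. We define $U$ as follows.
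\begin{itemize}
\item On input $1p$, it runs $S(p)$.
\item On input $0^cp$, it runs $U_0(p)$, except that before writing the $j$th query symbol of the run, it wastes between $\log j$ and $O(\log(j+1))$ steps.
\item On any other input, it halts without printing anything.
\end{itemize}
A machine that runs for $t$ steps writes at most $t$ query symbols. So $U$ still has overhead $\log t$.

Call the programs $0^cp$ \emph{ordinary}. Only they query the table, and in each stage we run them first. In $s\ge2$ steps, an ordinary program writes $O(s/\log s)$ query symbols. There are $2^{\ell-c}$ ordinary programs of length $\ell$. Summing over $\ell$, we find that for $g\ge2$ the total length of their queries up to the end of stage $g$ is at most
\begin{equation}\label{eq:total}
O\Bigl(\sum_{\ell\le g}\frac{2^{\ell-c}\,2^{g-\ell}}{g-\ell+1}\Bigr)\le C\,2^{g-c}\log g,
\end{equation}
where $C$ does not depend on $c$.

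Suppose that rule (b) is applied to $x$ at stage $g$. For a string $p$, write $\tau=g-1-|p|$. Call a position $(p,a)$ \emph{suitable} if
\begin{itemize}
\item $p$ is unused and $3\log n\le\tau\le4\log n$; and
\item when all tests are answered no, $U(1p)$ makes its $a$th test after more than $2^{\tau-1}$ and at most $\frac34\cdot2^\tau$ steps.
\end{itemize}
So far $U(1p)$ has made only $2^{\tau-1}$ steps, and so it has not reached this position. If we store $x$ there, then $U(1p)$ will find it, since nothing else is ever stored under $p$. It will print $x$ in a further $O(ng)\le2^\tau/4$ steps, by (\ref{eq:range}). This gives $\Kt^{\mathcal O}(x)\le|p|+1+\tau=V(x)$. Thus it is enough to show that some suitable position has escaped the queries of the ordinary programs.

\begin{claim}\label{clm:unused}
If $n_0$ is large enough, then at all times at least half of the strings of each length $\ell$ are unused.
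\end{claim}

\begin{proof}
Consider the strings of length $\ell$ that become used at stage $g'=\ell+1+\tau'$. Each is used to store a string of some length $n'\ge n_0$ with $3\log n'\le\tau'\le4\log n'$. This happens in response to a query of length $(n')^5\ge2^{5\tau'/4}$. By (\ref{eq:range}) we also have $\log g'\le\tau'$. So by (\ref{eq:total}) there are at most $2^\ell\cdot2C\tau'2^{-\tau'/4}$ such strings. The sum of this bound over $\tau'\ge3\log n_0$ is at most $2^{\ell-1}$ when $n_0$ is large.
\end{proof}

There is a constant $b$, independent of $c$, such that during its first $2^\tau$ steps $U(1p)$ makes a test at least once every $bg$ steps, as long as the answers are no. So each unused $p$ with $\tau$ in the required range has at least $2^\tau/(4bg)-1\ge2^\tau/(8bg)$ suitable positions. By (\ref{eq:range}), this range contains at least $\log n-1\ge(\log g)/2$ integers. By Claim~\ref{clm:unused}, each of them corresponds to at least $2^{g-\tau-2}$ unused strings $p$. The number of suitable positions is therefore at least
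\[
\frac{2^g\log g}{64\,bg}.
\]

By (\ref{eq:range}) again, a suitable position has $|p|\ge g-1-4g/5\ge g/6$. So every query to it has length at least $g/6$. By (\ref{eq:total}), the ordinary programs have queried at most
\[
\frac{6C\,2^{g-c}\log g}{g}
\]
suitable positions. Choose $c$ with $2^c>384\,bC$, and then choose $n_0$. Now a suitable position that has not been queried always exists, and $V(x)=\Kt^{\mathcal O}(x)$ for all $x$ of length at least $n_0$.
\end{proof}

Estimate (\ref{eq:total}) shows exactly what goes wrong for the players of Section~\ref{sec:players}. Under this machine, pooling programs of many lengths gains only a factor of $\log g$. That is not enough to run all the fast programs even once.

\section{Conclusion}

For plain programs and the usual universal machines, we have answered our research question: $\Kt$ cannot be computed in polynomial time. We have also seen that the question is more sensitive to the choice of machine than one might expect. Overhead $(\log t)^{1-\eps}$ permits a relativizing proof, and overhead $\log t$ does not. We expect that $\MKtP\notin\Poly$ in the unrelativized world for machines of the latter kind as well, but Theorem~\ref{thm:oracle} shows that this needs a different technique.

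Our bound is still far from the $2^{O(n)}$ steps of exhaustive search, and it applies only at a sparse set of input lengths. It would be interesting to remove either limitation. Extending it to bounded-error randomized algorithms would be a much larger step, since that would separate $\EXP$ from $\BPP$. Finally, Theorem~\ref{thm:hand} uses nothing about programs except how many there are of each length. We wonder whether it has applications to other explicit construction problems.

\end{document}
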